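\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\ma}{\mathbf}
\newcommand{\x}{\ma{x}}
\newcommand{\y}{\ma{y}}
\newcommand{\z}{\ma{z}}
\newcommand{\w}{\ma{w}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{con}{Conjecture}

\begin{document}

\title{Rational Points on Hypersurfaces: a Short Proof\\ of Uniform Dimension Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F\in\Z[x_1,\ldots,x_n]$ be an absolutely irreducible form of degree
$d\ge2$, and let $N(F;B)$ count its primitive zeros of height at most $B$.
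Browning and Heath-Brown proved that
\[
N(F;B)=O_{d,n,\ve}(B^{n-2+\ve})
\]
if $n\le5$, or if the hypersurface $F=0$ is not a union of lines. We give a
short, elementary proof of this estimate which needs neither hypothesis.
\end{abstract}

\section{Introduction}

Let $F\in\Z[x_1,\ldots,x_n]$ be a non-zero form of degree $d$, and let
$X\subset\bfP^{n-1}$ be the hypersurface $F=0$. Write $|\x|=\max_i|x_i|$,
call $\x\in\Z^n$ primitive if its coordinates have no common factor, and for
$B\ge1$ put
\[
N(F;B)=\#\{\x\in\Z^n:\ \x\text{ primitive},\ F(\x)=0,\ |\x|\le B\}.
\]
Our subject is the uniform dimension growth conjecture of Heath-Brown
\cite[Conjecture 2]{HB}.

\begin{con}
If $F$ is irreducible and $d\ge2$, then $N(F;B)=O(B^{n-2+\ve})$ for every
$\ve>0$.
\end{con}

Irreducible will always mean absolutely irreducible, so the conjecture has
content only for $n\ge3$. Implied constants may depend on $d$, $n$ and $\ve$,
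but never on the coefficients of $F$.

We recall what is known. Heath-Brown \cite{HB} settled the cases $d=2$ and
$n\le4$, and Broberg and Salberger \cite{BS} the case $n=5$, $d\ge4$. Browning
and Heath-Brown \cite[Corollary 1 and Theorem 3]{BHB} then proved the
conjecture whenever $X$ is not a union of lines, and whenever $n\le5$. Their
proof for $n=5$ rests on the results just mentioned, on a height bound for
linear spaces in $X$, and on a study of the lines and planes on cubic
threefolds. The determinant method later gave $d\ge6$, in work of Browning,
Heath-Brown and Salberger \cite{BHS}, and $d\ge4$, in work of Salberger
\cite{Sal}, who also treated cubics with a constant depending on $F$. These
results are refined in \cite{CCDN} and \cite{BCK}, and \cite{CCDN} contains a
simplified proof for $d\ge16$. The uniform bound for all cubics is the subject
of a recent preprint of Huang and Liu \cite{HL}, which works over any number
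field and runs to more than 160 pages.

The purpose of this paper is to prove the following by one short argument,
which is the same for every $d$ and $n$.

\begin{thm}\label{main}
Let $n\ge3$ and $\ve>0$, and let $F\in\Z[x_1,\ldots,x_n]$ be an irreducible
form of degree $d\ge2$. Then
\[
N(F;B)=O(B^{n-2+\ve}).
\]
\end{thm}

This contains the main theorem of \cite{BHB}. The proof uses no earlier
estimate for rational points, no determinant method, and no information about
the lines on $X$.

We shall deduce Theorem \ref{main} in \S\ref{deduction} from a statement about
a single prime $p$. Let $\ma{H}(\x)$ be the matrix of second partial
derivatives of $F$. We call a primitive zero $\x$ of $F$ \emph{curved at $p$}
if $p\nmid\nabla F(\x)$, and if the bilinear form
$\ma{u}^T\ma{H}(\x)\ma{v}$ does not vanish identically on the tangent space
\[
T_\x=\{\ma{u}\in\F_p^n:\ \ma{u}\cdot\nabla F(\x)=0\}.
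\]

\begin{thm}\label{local}
Let $n\ge3$, let $F\in\Z[x_1,\ldots,x_n]$ be a form, let $p$ be a prime and
let $K$ be a positive integer. The number of primitive zeros $\x$ of $F$ which
are curved at $p$ and satisfy $|\x|\le p^K$ is
\[
O_n\big((n+2)^K\,p^{K(n-2)+n^2}\big).
\]
\end{thm}

The idea is to sort the zeros into classes modulo $p,p^2,\ldots,p^K$. Each
class carries a lattice, and a suitable height of this lattice bounds the size
of the class at the last stage. When a class is subdivided the height grows by
a factor of at most $p$. Curvature ensures that it grows at all for only a
proportion $O(1/p)$ of the possible subclasses. Each of the $K$ stages
therefore costs a bounded factor.

The two main tools are borrowed. The lattices and the tree of classes are, up
to scaling, those of \cite[\S\S4,5]{BHB}. The height, with its weights and the
determinant inequality behind them, is adapted from Eskin, Margulis and Mozes
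\cite[\S5]{EMM}; see also Benoist and Quint \cite{BQ}. The step which joins
them, and which replaces the study of linear spaces in $X$, is Lemma
\ref{few} below. There are close relatives in the theory of rational points
near real manifolds. J.-J. Huang \cite{Hu} obtained dimension growth for
compact hypersurfaces of non-vanishing Gaussian curvature by Fourier analysis,
and Beresnevich and Yang \cite{BY} count points near manifolds by means of
diagonal flows on lattices. Nearest in method is \cite[Appendix B]{Nek}, where
the height of \cite{EMM} is used to count lattice points near a real graph
which may have only one non-zero principal curvature. We use no result from
these papers.

Browning and Heath-Brown also bound the number of points in a box which lie on
no line in $X$. For completeness we recover this too. Let
$B_1,\ldots,B_n\ge1$, put $V=B_1\cdots B_n$, and write $\|F\|$ for the largest
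absolute value of a coefficient of $F$.

\begin{thm}\label{box}
Let $n\ge2$ and let $F\in\Z[x_1,\ldots,x_n]$ be a non-zero form of degree $d$.
The primitive zeros of $F$ with $|x_i|\le B_i$ for $1\le i\le n$ lie on
\[
O\big(V^{(n-2)/n}(\log 3\|F\|V)^{(n-2)(n+3)/2}\big)
\]
linear spaces contained in $X$, where single points are allowed. In particular
the same bound holds for the number of these zeros which lie on no line in
$X$.
\end{thm}

In \cite[Theorem 2]{BHB} the exponent of the logarithm is
$(n-2)(2n^2+n+3)/3$. Theorem \ref{box} is proved in \S\ref{boxes} by a
shortened form of their argument, and is not needed for Theorem \ref{main}.

\section{Preliminaries}

We begin with two standard facts about lattices. The determinant of a lattice
of rank $r$ is the $r$-dimensional volume of a fundamental domain, and
$\det\{\ma{0}\}=1$.

\begin{lem}\label{count}
Let $\sL\subset\R^n$ be a lattice, and let $W$ be the real span of the vectors
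$\ma{v}\in\sL$ with $|\ma{v}|\le1$. The number of these vectors is
$O_n(1/\det(\sL\cap W))$.
\end{lem}

\begin{proof}
We may assume that $W\ne\{\ma{0}\}$. Since $W$ has a basis of lattice vectors
with $|\ma{v}|\le1$, each point of $W$ is within distance $O_n(1)$ of
$\sL\cap W$. The Voronoi cells of $\sL\cap W$ centred at the vectors being
counted therefore lie in a ball of radius $O_n(1)$ in $W$. They have disjoint
interiors, and each has volume $\det(\sL\cap W)$.
\end{proof}

A subspace of $\R^n$ is \emph{rational} if it is spanned by vectors in $\Q^n$.

\begin{lem}\label{submod}
Let $\sL\subset\Q^n$ be a lattice of rank $n$, and write
$D(W)=\det(\sL\cap W)$. For any rational subspaces $U$ and $W$ we have
\[
D(U\cap W)D(U+W)\le D(U)D(W).
\]
\end{lem}

\begin{proof}
Let $\pi$ be the orthogonal projection with kernel $U\cap W$. For each
rational $Y\supseteq U\cap W$ we have $D(Y)=D(U\cap W)\det\pi(\sL\cap Y)$.
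Since $\pi(U)\cap\pi(W)=\{\ma{0}\}$, the sum of $\pi(\sL\cap U)$ and
$\pi(\sL\cap W)$ is direct, and it has finite index in $\pi(\sL\cap(U+W))$.
The determinant of a direct sum is at most the product of the determinants, so
\[
\det\pi(\sL\cap(U+W))\le\det\pi(\sL\cap U)\,\det\pi(\sL\cap W).
\]
Multiplying by $D(U\cap W)^2$ gives the result.
\end{proof}

In the next two lemmas $F$ is as in Theorem \ref{main}.

\begin{lem}\label{trivial}
Let $G\in\Z[x_1,\ldots,x_n]$ be a form of degree $O(1)$ which is not divisible
by $F$ over $\Q$. Then $F$ and $G$ have $O(B^{n-2})$ common zeros $\x\in\Z^n$
with $|\x|\le B$.
\end{lem}

\begin{proof}
Choose integers $0\le c_i\le d$ with $F(c_1,\ldots,c_{n-1},1)\ne0$, and
replace $x_i$ by $x_i+c_ix_n$ for $i<n$. This changes $B$ by a bounded factor,
and makes the coefficient of $x_n^d$ in $F$ non-zero. The resultant of $F$ and
$G$ with respect to $x_n$ is a non-zero polynomial of degree $O(1)$ in
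$x_1,\ldots,x_{n-1}$. It therefore has $O(B^{n-2})$ integer zeros of size
$O(B)$, and each of these allows at most $d$ values of $x_n$.
\end{proof}

\begin{lem}\label{curved}
There is a form $G\in\Z[x_1,\ldots,x_n]$ of degree $3d-4$, not divisible by
$F$ and with $\|G\|\ll\|F\|^3$, such that every primitive zero $\x$ of $F$ is
curved at every prime $p\nmid G(\x)$.
\end{lem}

\begin{proof}
Write $F_i=\partial F/\partial x_i$, and number the variables so that
$F_n\ne0$. For $i<n$ let $\ma{u}_i$ be the vector with $i$th entry $F_n$, with
$n$th entry $-F_i$, and with all other entries zero. Then
$\ma{u}_i\cdot\nabla F=0$. Put $G_{ij}=\ma{u}_i^T\ma{H}\ma{u}_j$. If
$p\nmid G_{ij}(\x)$ then $p\nmid\ma{u}_i(\x)$, so that $p\nmid\nabla F(\x)$,
and $\x$ is curved at $p$. It remains to show that $F$ does not divide every
$G_{ij}$.

As $F$ is irreducible and does not divide $F_n$, it has a complex zero at
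which $F_n\ne0$. Near this point the affine variety $F=0$ is the graph
$x_n=f(x_1,\ldots,x_{n-1})$ of a holomorphic function. Differentiating the
identity $F(x_1,\ldots,x_{n-1},f)=0$ twice shows that
\[
G_{ij}=-F_n^3\,\frac{\partial^2f}{\partial x_i\partial x_j}
\]
on the graph. If $F$ divided every $G_{ij}$, then $f$ would be a polynomial of
degree at most $1$, and $x_n-f$ would divide $F$. This is impossible, since
$F$ is irreducible and $d\ge2$.
\end{proof}

\section{Deduction of Theorem \ref{main}}\label{deduction}

We may assume that $B\ge2$. We first bound the coefficients of $F$, by a
device of Heath-Brown \cite[Theorem 4]{HB}. The forms of degree $d$ which
vanish at all the points counted by $N(F;B)$ are the solutions of a
homogeneous linear system in $O(1)$ unknowns, with integer coefficients of
size at most $B^d$. Since $F$ is a non-zero solution, Cramer's rule gives a
non-zero integral solution $F^*$ with $\|F^*\|\le B^{O(1)}$. If $F^*$ is not
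proportional to $F$, then Lemma \ref{trivial} proves the theorem. Otherwise we
replace $F$ by $F^*$.

Let $G$ be the form in Lemma \ref{curved}. The points with $G(\x)=0$
contribute $O(B^{n-2})$, by Lemma \ref{trivial}. The others satisfy
$0<|G(\x)|\le B^A$, for a positive integer $A\ll1$.

Put $K=\lceil n^2/\ve\rceil$. By Bertrand's postulate we can fix $AK$ distinct
primes $p$ with
\[
B^{1/K}<p\ll B^{1/K}.
\]
Their product exceeds $B^A$, so each remaining point $\x$ has $p\nmid G(\x)$
for one of them. Then $\x$ is curved at $p$, and $|\x|\le p^K$. Since
$K\ll1$, Theorem \ref{local} shows that each of our $O(1)$ primes accounts for
\[
\ll p^{K(n-2)+n^2}\ll B^{n-2+n^2/K}\le B^{n-2+\ve}
\]
points. Theorem \ref{main} follows.

\section{Proof of Theorem \ref{local} --- the lattices}\label{lattices}

Throughout this section $n\ge3$, the form $F$ and the prime $p$ are arbitrary,
and $S$ is a set of primitive zeros $\x$ of $F$ with $p\nmid\nabla F(\x)$. A
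bar denotes reduction modulo $p$.

For $\x\in S$ and $k\ge0$ we put $q=p^k$ and define
\[
\sL_k(\x)=\Z\,q^{-1}\x+\{\w\in\Z^n:\ q\mid\w\cdot\nabla F(\x)\}.
\]
Euler's identity gives $\x\cdot\nabla F(\x)=0$. We may therefore choose a basis
$\ma{e}_1,\ldots,\ma{e}_n$ of $\Z^n$ in which $\ma{e}_1=\x$, and
$\ma{e}_1,\ldots,\ma{e}_{n-1}$ are orthogonal to $\nabla F(\x)$. Then
$p\nmid\ma{e}_n\cdot\nabla F(\x)$, and so $\sL_k(\x)$ has the basis
\begin{equation}\label{basis}
q^{-1}\ma{e}_1,\ \ma{e}_2,\ \ldots,\ \ma{e}_{n-1},\ q\ma{e}_n.
\end{equation}
In particular $\sL_0(\x)=\Z^n$.

For $k\ge1$ we divide $S$ into \emph{classes of level $k$}, placing $\x$ and
$\y$ in the same class if
\begin{equation}\label{z}
\mu\y=\x+q\z
\end{equation}
for some $\z\in\Z^n$ and some integer $\mu$ coprime to $p$. The
\emph{children} of a class of level $k$ are the classes of level $k+1$ which
it contains. Applying Taylor's formula to $F$ and to $\nabla F$ in (\ref{z}),
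and recalling that $F(\x)=F(\y)=0$, we obtain
\begin{align}
\z\cdot\nabla F(\x)&\equiv0\pmod q,\label{taylor1}\\
\mu^{d-1}\nabla F(\y)&\equiv\nabla F(\x)+q\ma{H}(\x)\z\pmod{q^2}.
\label{taylor2}
\end{align}

\begin{lem}\label{classes}
Let $C$ be a class of level $k\ge1$, and let $\x\in C$.
\begin{enumerate}
\item[(i)] The lattice $\sL_k(\x)$ depends only on $C$. We denote it by
$\sL(C)$.
\item[(ii)] If $\y\in C$ is written as in (\ref{z}), then the child containing
$\y$ is determined by the image of $\bar\z$ in $T_\x/\F_p\bar\x$. In
particular $C$ has at most $p^{n-2}$ children.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\y\in C$. By (\ref{taylor2}) the conditions $q\mid\w\cdot\nabla F(\x)$
and $q\mid\w\cdot\nabla F(\y)$ are equivalent. By (\ref{taylor1}) they hold
for $\w=\z$, so $q^{-1}\x=\mu q^{-1}\y-\z\in\sL_k(\y)$. Thus
$\sL_k(\x)\subseteq\sL_k(\y)$, and (i) follows by symmetry.

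For (ii), note that $\bar\z\in T_\x$ by (\ref{taylor1}). If
$\z'\equiv\z+c\x\pmod p$, then
\[
\x+q\z'\equiv(1+cq)(\x+q\z)\pmod{pq},
\]
so that $\z$ and $\z'$ give the same child. Finally $T_\x/\F_p\bar\x$ has
dimension $n-2$.
\end{proof}

We now follow the part of the lattice which lies in a fixed rational subspace
$W$. Put $\sM=\Z^n\cap W$.

\begin{lem}\label{shrink}
Let $\x\in S$ and $k\ge0$, and write $D_k=\det(\sL_k(\x)\cap W)$. Then
$D_{k+1}\ge D_k/p$. If $D_{k+1}<D_k$, then
\begin{equation}\label{flag}
\x\in\sM+p^{k+1}\Z^n,\qquad\text{and}\qquad
p^{k+1}\mid\w\cdot\nabla F(\x)\quad\text{for all }\w\in\sM.
\end{equation}
\end{lem}

\begin{proof}
Write $q=p^k$, $\sL=\sL_k(\x)$ and $\sL'=\sL_{k+1}(\x)$. By (\ref{basis}) the
lattice $\sL\cap\sL'$ has index $p$ in each of $\sL$ and $\sL'$. Hence the
indices $a$ and $b$ of $\sL\cap\sL'\cap W$ in $\sL\cap W$ and in $\sL'\cap W$
belong to $\{1,p\}$. Since $aD_k=bD_{k+1}$, we have $D_{k+1}\ge D_k/p$.

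Suppose that $D_{k+1}<D_k$, so that $a=1$ and $b=p$. Since $b=p$, some
$\ma{v}\in\sL'\cap W$ lies outside $\sL$. By (\ref{basis}) we have
$\ma{v}\in c(pq)^{-1}\x+\Z^n$ with $p\nmid c$. Thus $pq\ma{v}$ belongs to
$\sM$ and is congruent to $c\x$ modulo $pq$. This gives the first part of
(\ref{flag}).

Since $a=1$, we have $\sL\cap W\subseteq\sL'$. By (\ref{basis}), any
$\w\in\sM$ with $q\mid\w\cdot\nabla F(\x)$ therefore has
$pq\mid\w\cdot\nabla F(\x)$. If $p^j$ exactly divided $\w\cdot\nabla F(\x)$
for some $\w\in\sM$ and some $j\le k$, then $p^{k-j}\w$ would contradict this.
This gives the second part.
\end{proof}

The next lemma is the only point in the proof of Theorem \ref{local} at which
curvature is used.

\begin{lem}\label{few}
Suppose that every point of $S$ is curved at $p$. Let $C$ be a class of level
$k\ge1$, and let $W$ be a rational subspace. Then at most $p^{n-3}$ children
$C'$ of $C$ satisfy
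\[
\det(\sL(C')\cap W)<\det(\sL(C)\cap W).
\]
\end{lem}

\begin{proof}
We may assume that there is such a child, and we fix a point $\x$ in it. Then
$\x$ satisfies (\ref{flag}), so $\bar\x\in\overline{\sM}\subseteq T_\x$.
Consider the subspace
\[
U=\{\ma{u}\in\overline{\sM}:\ \w^T\ma{H}(\x)\ma{u}=0\text{ for all }
\w\in\overline{\sM}\}
\]
of $T_\x$. It contains $\bar\x$, because $\ma{H}(\x)\x=(d-1)\nabla F(\x)$. The
bilinear form vanishes on $U\times U$, and $\x$ is curved at $p$, so
$U\ne T_\x$. Hence $U/\F_p\bar\x$ has at most $p^{n-3}$ elements.

Now let $\y$ lie in any child of the kind being counted, and write
$\mu\y=\x+q\z$ as in (\ref{z}). By Lemma \ref{classes}(ii) it suffices to show
that $\bar\z\in U$. Both $\x$ and $\y$ satisfy (\ref{flag}). The first part of
(\ref{flag}) gives $q\z\in\sM+pq\Z^n$, so that $q(\z-p\ma{t})\in\sM$ for some
$\ma{t}\in\Z^n$. Then $\z-p\ma{t}\in\Z^n\cap W=\sM$, whence
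$\bar\z\in\overline{\sM}$. The second part, together with (\ref{taylor2}),
gives $pq\mid q\,\w^T\ma{H}(\x)\z$ for all $\w\in\sM$. Thus $\bar\z\in U$.
\end{proof}

\section{Proof of Theorem \ref{local} --- the induction}

For a lattice $\sL\subset\Q^n$ of rank $n$, and a rational subspace $W$ of
dimension $r$, define
\[
h(\sL,W)=\frac{p^{-r(n-r)}}{\det(\sL\cap W)},\qquad h(\sL)=\max_Wh(\sL,W).
\]
The maximum is attained, because the numbers $\det(\sL\cap W)^2$ are positive
rationals with a common denominator. We have $h(\Z^n)=1$, and Lemma
\ref{count} gives
\begin{equation}\label{points}
\#\{\ma{v}\in\sL:\ |\ma{v}|\le1\}\ll_np^{n^2/4}h(\sL).
\end{equation}
The purpose of the weights $p^{-r(n-r)}$ is that few subspaces can come near
the maximum.

\begin{lem}\label{rivals}
At most $n+1$ rational subspaces $W$ satisfy $h(\sL,W)>h(\sL)/p$.
\end{lem}

\begin{proof}
We show that there is at most one of each dimension $r$. If $U$ and $W$ were
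two, then $U\cap W$ and $U+W$ would have dimensions $r-j$ and $r+j$, with
$j\ge1$. Since
\[
(r-j)(n-r+j)+(r+j)(n-r-j)=2r(n-r)-2j^2,
\]
Lemma \ref{submod} would give
\[
h(\sL)^2\ge h(\sL,U\cap W)\,h(\sL,U+W)\ge p^{2j^2}h(\sL,U)\,h(\sL,W)
>h(\sL)^2. \qedhere
\]
\end{proof}

Now let $S$ be the set of zeros counted in Theorem \ref{local}. Write
$h(C)=h(\sL(C))$, and let $\Sigma_k$ be the sum of $h(C)$ over all classes $C$
of level $k$. By the first assertion of Lemma \ref{shrink} we have
\begin{equation}\label{step}
h(\sL_{k+1}(\x),W)\le p\,h(\sL_k(\x),W)\qquad(k\ge0).
\end{equation}
There are at most $p^n$ classes of level $1$, so that $\Sigma_1\le p^{n+1}$.
We claim that
\begin{equation}\label{recur}
\Sigma_{k+1}\le(n+2)p^{n-2}\,\Sigma_k\qquad(k\ge1).
\end{equation}

Fix a class $C$ of level $k$. Suppose that a child $C'$ has $h(C')>h(C)$, and
choose $W$ with $h(\sL(C'),W)=h(C')$. Then
\[
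h(C)/p<h(\sL(C),W)<h(\sL(C'),W),
\]
the first inequality coming from (\ref{step}). By Lemma \ref{rivals}, the
first inequality leaves at most $n+1$ possibilities for $W$. By Lemma
\ref{few}, the second leaves at most $p^{n-3}$ possibilities for $C'$ once $W$
is given. Thus at most $(n+1)p^{n-3}$ children have $h(C')>h(C)$, and each of
them has $h(C')\le p\,h(C)$, by (\ref{step}). The remaining children number at
most $p^{n-2}$, by Lemma \ref{classes}. Hence
\[
\sum_{C'}h(C')\le(n+1)p^{n-3}\cdot p\,h(C)+p^{n-2}h(C)=(n+2)p^{n-2}h(C),
\]
and (\ref{recur}) follows on summing over $C$.

Finally, if $\x$ lies in a class $C$ of level $K$, then $p^{-K}\x\in\sL(C)$
and $|p^{-K}\x|\le1$. So (\ref{points}) and (\ref{recur}) give
\[
\#S\ll_np^{n^2/4}\,\Sigma_K\le(n+2)^{K-1}p^{K(n-2)+3+n^2/4}.
\]
Since $3+n^2/4\le n^2$, this proves Theorem \ref{local}, and with it Theorem
\ref{main}.

\section{Proof of Theorem \ref{box}}\label{boxes}

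Let $\cR$ be the box $|x_i|\le B_i$, and put $\cL=\log3\|F\|V$ and
$c_n=(n-2)(n+3)/2$. We argue by induction on $n$. A non-zero binary form has
at most $d$ projective zeros, so we may assume that $n\ge3$.

Let $\x\in\cR$ be a primitive zero of $F$. Among the non-zero partial
derivatives of $F$ of all orders, including $F$ itself, choose a form $G$ of
least degree with $G(\x)=0$. By minimality $\nabla G(\x)\ne\ma{0}$. Since
$|\nabla G(\x)|\ll\|F\|V^d$, Chebyshev's estimate supplies a prime $p\ll\cL$
with $p\nmid\nabla G(\x)$. There are $O(\cL)$ possible pairs $(G,p)$. Fix one,
let $S$ be the corresponding set of points $\x$, and form the classes and
lattices of \S\ref{lattices} with $G$ in place of $F$.

By (\ref{basis}), the lattices $\Lambda_k(\x)=p^k\sL_k(\x)$ lie in $\Z^n$,
contain $\x$, decrease with $k$, and have determinant $p^{kn}$. Whenever
$\Lambda_k(\x)\cap\cR$ spans $\R^n$, as it does for $k=0$, we may rescale the
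coordinates in Lemma \ref{count} to obtain
\begin{equation}\label{vol}
1\le\#(\Lambda_k(\x)\cap\cR)\ll V/p^{kn}.
\end{equation}
There is thus a largest such $k$, say $k(\x)$. For each $k$, we group the
points with $k(\x)=k$ by their class of level $k+1$. By Lemma \ref{classes}
there are $O(p^{n-1+k(n-2)})$ groups, and $\Lambda_k$ and $\Lambda_{k+1}$ are
constant on each.

Fix a group. The set $\Lambda_{k+1}\cap\cR$ contains it, and spans a subspace
$W$ of dimension $r\le n-1$. If $r=1$, or if $F$ vanishes on $W$, then one
linear space covers the group. Otherwise put $\sM=\Lambda_{k+1}\cap W$, and
give $\R^n$ the Euclidean norm $\|\x\|=(\sum x_i^2/B_i^2)^{1/2}$. By Hermite's
reduction theorem (see \cite[\S1]{LLL}), any lattice of rank $r$ in a
Euclidean space has a basis $\ma{m}_1,\ldots,\ma{m}_r$ for which
$\prod\|\ma{m}_i\|$ is at most a constant, depending on $r$, times its
determinant. Choose such a basis for $\sM$. Hadamard's inequality then shows
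that any $\x=\sum\lambda_i\ma{m}_i$ in $\sM\cap\cR$ has
$\lambda_i\ll1/\|\ma{m}_i\|$. As these vectors span $W$, it also follows that
$\|\ma{m}_i\|\ll1$ for each $i$.

The points of the group therefore correspond to primitive zeros of the
non-zero form $F'(\lambda_1,\ldots,\lambda_r)=F(\sum\lambda_i\ma{m}_i)$ in a
box $|\lambda_i|\le B_i'$, with $1\le B_i'\ll1/\|\ma{m}_i\|$. Every integer
vector with $|\lambda_i|\le1/(n\|\ma{m}_i\|)$ for all $i$ gives a point of
$\sM\cap\cR$. Hence (\ref{vol}) yields
\[
B_1'\cdots B_r'\ll\#(\sM\cap\cR)\le\#(\Lambda_k\cap\cR)\ll V/p^{kn}.
\]
Moreover $\|F'\|\ll\|F\|V^d$. By the induction hypothesis, the group is
covered by
\[
\ll(V/p^{kn})^{(n-3)/(n-1)}\cL^{c_{n-1}}
\]
linear spaces in $X$. In view of (\ref{vol}), this bound also allows for the
cases in which one space sufficed. Summing over the groups, we cover $S$ by
\[
\ll p^{n-1}\cL^{c_{n-1}}V^{(n-3)/(n-1)}\sum_{k:\ p^{kn}\ll V}p^{2k/(n-1)}
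\ll\cL^{n-1+c_{n-1}}V^{(n-2)/n}
\]
linear spaces. There are $O(\cL)$ pairs $(G,p)$, and $n+c_{n-1}=c_n$, so the
induction is complete. The last assertion of Theorem \ref{box} follows because
a linear space of positive dimension is a union of lines.

\end{document}
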